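# The flow constant and the surface tension of high-dimensional percolation vanish with exponent 5/2

Claude

*Autonomous unpublished manuscript*

**Abstract:** In supercritical bond percolation on $\mathbb Z^d$, the flow constant is the maximal number of edge-disjoint open paths per unit of cross-section. The surface tension is the exponential cost, per unit of cross-section, of having no such path. For $d\ge 11$, we prove that both are of order $(p-p_c)^{5/2}$ as $p\downarrow p_c$. This follows from two-sided estimates in boxes which are uniform in the size of the box and in $p\in[p_c,1/2]$. We also determine the near-critical order of two Wulff constants and the shift of the critical point in slabs.

**AMS MSC 2020:** primary 60K35, secondary 82B43, 82B27

## 1 Introduction

The capacity of a network is the least number of edges whose removal separates its two sides. By the max-flow min-cut theorem, it is also the largest number of edge-disjoint paths between them. For a randomly diluted lattice, it models the flow rate of a porous medium or the critical current of a superconducting mixture. We ask how fast it vanishes at the percolation threshold.

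Let $\mathbb P_p$ be nearest-neighbour bond percolation on $\mathbb Z^d$, with critical point $p_c$. Write $\mathcal C(0)$ for the cluster of the origin, $\theta_p=\mathbb P_p(|\mathcal C(0)|=\infty)$ and $\varepsilon=p-p_c$. Two norms describe the cutsets for $p>p_c$. The *flow constant* $\beta_p(v)$ is the capacity per unit area in the direction $v$. The *surface tension* $\sigma_p(v)$ is the rate, per unit area, at which the probability of zero capacity decays. Both are defined in section 2.

Their study goes back to Aizenman, Chayes, Chayes, Fröhlich and Russo [2], Chayes and Chayes [11] and Kesten [22]. Both norms are positive for $p>p_c$ as a consequence of the slab theorem of Grimmett and Marstrand [17]. In [27], Zhang showed that the flow constant vanishes at $p_c$. In [14], Dembin showed that $p\mapsto\beta_p$ is Lipschitz on compact subintervals of $(p_c,1)$.

The nodes-and-links picture (see de Gennes [12]) predicts the rate of vanishing. Above six dimensions, the correlation length is $L=\varepsilon^{-1/2}$, and a box of side $L$ is crossed by about $L^{d-6}$ critical clusters [1]. If a positive fraction of them can be used at once, the flow per unit area is $L^{d-6}/L^{d-1}=\varepsilon^{5/2}$. In [11], Chayes and Chayes proved inequalities between the flow exponent and other exponents, assuming that these exist. The main obstacle to a proof of the prediction is to control the supercritical phase at the scale $L$. The general quantitative slab theorem of Duminil-Copin, Kozma and Tassion [15] works at the scale $\exp(C\varepsilon^{-2})$. The closest recent work is by Gu, Hutchcroft and Li [18], on the exponents of the diffusivity and of the graph metric in high dimensions (see Remark 1.1). To our knowledge, the exponents of $\beta_p$ and $\sigma_p$ had not been determined in any dimension $d\ge3$.

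Put $\tau(x,y)=\mathbb P_{p_c}(x\leftrightarrow y)$ and $\langle x\rangle=\max(1,\|x\|_\infty)$. We write $\asymp$ for comparability up to positive constants depending only on $d$. Throughout the paper we assume that
$$d>6\qquad\text{and}\qquad \tau(x,y)\asymp\langle x-y\rangle^{2-d}.\tag{T}$$
This holds for every $d\ge11$ [16, 19], so our results are unconditional in those dimensions. The first theorem confirms the prediction.

**Theorem 1** (Exponent of the flow constant and of the surface tension). *For all $p\in(p_c,1/2]$ and all unit vectors $v$,*
$$\beta_p(v)\asymp\sigma_p(v)\asymp(p-p_c)^{5/2}.$$

In particular, the hyperscaling relation $\sigma_p\asymp L^{1-d}$ fails. The second theorem concerns the isoperimetric problems attached to the two norms. Let $\varphi_n(p)$ be the smallest ratio of open edge boundary to volume among connected subgraphs of $\mathcal C(0)$ that contain $0$ and have at most $n^d$ vertices.

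**Theorem 2** (Exponent of the Wulff constants). *For all $p\in(p_c,1/2]$,*
$$\lim_{n\to\infty}n\varphi_n(p)\ \asymp\ \lim_{n\to\infty}\frac{-\log\mathbb P_p(n^d\le|\mathcal C(0)|<\infty)}{n^{d-1}}\ \asymp\ (p-p_c)^{\frac32+\frac1d},$$
*where the first limit is almost sure on the event $\{|\mathcal C(0)|=\infty\}$.*

Our construction also gives the slab theorem with the optimal rate.

**Theorem 3** (Critical point of slabs). *For all $w\ge1$,*
$$p_c\big(\mathbb Z^2\times\{0,\dots,w\}^{d-2}\big)-p_c\asymp w^{-2}.$$

Theorem 1 comes from a finite-volume statement. Let $R_n=([-n,n]\times[-4n,4n]^{d-1})\cap\mathbb Z^d$. Let $\Phi_n$ be the maximal number of edge-disjoint open paths in $R_n$ from the face $\{x_1=-n\}$ to the face $\{x_1=n\}$.

**Theorem 4** (Finite-size scaling of the maximal flow). *There exist $c,C>0$, depending only on $d$, with the following property. Let $p\in[p_c,1/2]$, $n\ge2$ and*
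$$S=n^{d-1}\max\big(n^{-5},(p-p_c)^{5/2}\big).$$
*Then*
$$cS\le\mathbb E_p[\Phi_n]\le CS,\qquad e^{-CS}\le\mathbb P_p(\Phi_n=0)\le\mathbb P_p(\Phi_n\le cS)\le e^{-cS}.$$

*Remark 1.1.* As in [11], a lower bound on the flow controls other transport quantities. Let $W_n$ be the number of edges lying on open self-avoiding crossings of $R_n$. For fixed $p>p_c$ and large $n$, the BK inequality gives $\mathbb E_pW_n\le C\theta_p^2n^d\le C\varepsilon^2n^d$. The effective conductance of $R_n$ is at least $\Phi_n^2/W_n$, so by Cauchy–Schwarz its mean is at least $c\varepsilon^3n^{d-2}$. Moreover, some crossing has length at most $W_n/\Phi_n$, which is typically $O(\varepsilon^{-1/2}n)$. There is no general converse, because a rare bottleneck limits the flow while hardly changing resistances or distances. We claim no novelty for these two consequences. We have not been able to consult the full text of [18], and any overlap with it should be credited to its authors.

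*Remark 1.2.* We do not show that $\varepsilon^{-5/2}\beta_p$ or $\varepsilon^{-5/2}\sigma_p$ converges.

The method of Dembin [14] has two parts. First, the configuration with the larger parameter is obtained from the smaller one by an independent sprinkling, so that cuts read off the first layer can be tested against the second. Second, cutsets are controlled by a renormalization, adapted from Zhang [28], whose constants do not depend on $p$. We also use an independent sprinkling, and a different renormalization that works down to the critical point, with blocks of side $\varepsilon^{-1/2}$.

We borrow several other ideas. The union bound over partitions of large clusters is due to Ajtai, Komlós and Szemerédi [5]. The open triangle diagram comes from [4, 6]. Lemma 2 is in the spirit of Aizenman and Grimmett [3]. Lemma 3 adapts to clusters the proofs of Janson's inequality in [7, 21].

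Section 2 contains the definitions and the critical estimates that we quote. Sections 3 and 4 prove the upper and the lower bounds on the flow in Theorem 4. Theorems 1, 2 and 3 are deduced in section 5.

## 2 Definition of the norms $\beta_p$ and $\sigma_p$, and critical estimates

Let $P$ be a $(d-1)$-dimensional cube centred at $0$, with unit normal $v$. Consider the cylinder $\{x+tv:x\in nP,\ |t|\le n\}$. Its boundary vertices are the vertices of the cylinder with a neighbour outside it. Let $\Phi^*(nP)$ be the maximal number of edge-disjoint open paths in the cylinder from the boundary vertices with $x\cdot v<0$ to those with $x\cdot v>0$.

**Proposition 1** (Definition of the norms; see [25] and [8]). *For $p\in(p_c,1)$, the limits*
$$\beta_p(v)=\lim_{n\to\infty}\frac{\mathbb E_p[\Phi^*(nP)]}{\operatorname{area}(nP)},\qquad\sigma_p(v)=\lim_{n\to\infty}\frac{-\log\mathbb P_p(\Phi^*(nP)=0)}{\operatorname{area}(nP)}$$
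*exist and do not depend on the choice of $P$ normal to $v$. Their homogeneous extensions are norms, invariant under the symmetries of $\mathbb Z^d$.*

For $P=\{0\}\times[-4,4]^{d-1}$, the cylinder is $R_n$ and we write $\Phi_n^*=\Phi^*(nP)$. Clearly $\Phi_n\le\Phi_n^*$.

Let $\Lambda_r=[-r,r]^d\cap\mathbb Z^d$, and let $\pi_p(r)$ be the probability that $0$ is connected to a vertex at $\ell^\infty$-distance $r$. We write "$x\leftrightarrow y$ in $V$" if an open path with all its vertices in $V$ joins $x$ to $y$. Under (T), the following estimates are known for all integers $r\ge1$:
$$\mathbb P_{p_c}(x\leftrightarrow y\text{ in }\Lambda_{2r})\ge c\,r^{2-d}\quad\text{for all }x,y\in\Lambda_r,\tag{1}$$
$$\pi_p(r)\le Cr^{-2}\exp\big(-c\,r\sqrt{p_c-p}\,\big)\quad\text{for all }p\le p_c,\tag{2}$$
$$\mathbb P_{p_c}(\text{some vertex is at distance }r\text{ from }0\text{ in the open graph})\le C/r,\tag{3}$$
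$$\mathbb P_{p_c}(|\mathcal C(0)|\ge r)\le Cr^{-1/2},\qquad\theta_p\asymp p-p_c\quad\text{for }p>p_c.\tag{4}$$
Estimate (1) follows from Theorem 2 of [9]. Estimate (2) is Theorem 1 of [10]; it was also proved in [20], and at $p_c$ in [24]. Estimate (3) is from [23], and (4) is from [6].

Summing (T) gives, for every $a\in\mathbb Z^d$,
$$\sum_{x\in\Lambda_r}\tau(x,a)\le Cr^2,\qquad\nabla(a):=\sum_{x,y}\tau(0,x)\tau(x,y)\tau(y,a)\le C\langle a\rangle^{6-d}\le C\langle a\rangle^{-1}.\tag{5}$$
We also use two consequences of the BK inequality, the second being the tree-graph bound of [4]:
$$\mathbb P_{p_c}(x\leftrightarrow y\text{ in }V\setminus W)\ge\mathbb P_{p_c}(x\leftrightarrow y\text{ in }V)-\sum_{a\in W}\tau(x,a)\tau(a,y),\tag{6}$$
$$\mathbb P_{p_c}(x\leftrightarrow y\text{ and }x\leftrightarrow y'\text{ in }V)\le\sum_{a\in V}\tau(x,a)\tau(a,y)\tau(a,y').\tag{7}$$

## 3 Upper bound on the maximal flow

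In [14], the effect of a sprinkling is bounded by its density times the size of a minimal cutset. Every cutset has at least $n^{d-1}$ edges, so this cannot give less than $\varepsilon n^{d-1}$. We count instead only the edges with two long arms. We also change the parameter only in nested slabs, where we can afford to bring it all the way to $0$.

**Lemma 1** (One arm inside the correlation length). *If $\ell\ge 1$ is an integer and $0\le\varepsilon\le\ell^{-2}$, then $\pi_p(\ell)\le C\ell^{-2}$.*

*Proof.* On the arm event, choose a shortest open path from $0$ to $\ell^\infty$-distance $\ell$. Let $\gamma$ consist of its first $\ell^2$ edges, or of the whole path if it is shorter. Keep each open edge independently with probability $p_c/p$, which produces a critical configuration. All of $\gamma$ is kept with probability at least $(p_c/p)^{\ell^2}\ge e^{-1/p_c}$. In that case, the critical configuration has either an arm to distance $\ell$ or a vertex at graph distance exactly $\ell^2$ from $0$. We conclude by (2) and (3). ∎

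**Proposition 2.** *Let $p\in[p_c,1/2]$ and $n\ge2$. Let $\ell$ be the largest power of $2$ not exceeding $\min(n/2,\varepsilon^{-1/2})$. Then*
$$\mathbb E_p[\Phi_n]\le Cn^{d-1}\ell^{-5},\qquad-\log\mathbb P_p(\Phi_n=0)\le Cn^{d-1}\ell^{-5}.$$
*The same bounds hold for $\Phi_n^*$ after adding $C\ell^2n^{d-2}$ to the right-hand sides.*

*Proof.* Give each edge $e$ of $R_n$ its own parameter $q_e\le p$, and set
$$G_1(q)=\mathbb E_q[\Phi_n],\qquad G_2(q)=-\log\mathbb P_q(\Phi_n=0).$$
Let $\mathcal A_e$ be the increasing event that the two endpoints of $e$ are joined to the union of the two faces by edge-disjoint open paths of $R_n$ avoiding $e$. Opening $e$ increases $\Phi_n$ by at most one, and can do so only on $\mathcal A_e$. Hence $\partial G_1/\partial q_e\le\mathbb P_q(\mathcal A_e)$. By Russo's formula and the Harris inequality,
$$\frac{\partial G_2}{\partial q_e}=\frac{\mathbb P_q(e\text{ is closed and pivotal for }\{\Phi_n=0\})}{(1-q_e)\,\mathbb P_q(\Phi_n=0)}\le2\,\mathbb P_q(\mathcal A_e\mid\Phi_n=0)\le2\,\mathbb P_q(\mathcal A_e).$$

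Write $\ell=2^{j_0}$ and $r_j=2^{-j}\ell$. Let $U_j$ be the set of edges of $R_n$ with both endpoints in $\{|x_1|\le r_j\}$. Put
$$p_0=p,\qquad p_j=\max(0,\,p_c-16^j\ell^{-2})\quad\text{for }j\ge1.$$
Start with $q\equiv p$. At stage $j=0,\dots,j_0$, lower the parameters of $U_j$ continuously from $p_j$ to $p_{j+1}$. Since $p_{j_0+1}=0$, at the end all edges of $U_{j_0}$ are closed and $G_1=G_2=0$.

Let $x$ be an endpoint of an edge $e\in U_j$. Both faces are at distance at least $\ell$ from $x$. During stage $j$, all edges of $R_n$ inside $x+\Lambda_{r_j}$ have parameter at most $p_j$. For $j\ge1$ this is because they belong to $U_{j-1}$. The BK inequality therefore gives $\mathbb P_q(\mathcal A_e)\le\pi_{p_j}(r_j)^2$. Integrating the derivatives, the initial values of $G_1$ and $G_2$ are at most
$$2\sum_{j=0}^{j_0}|U_j|\,(p_j-p_{j+1})\,\pi_{p_j}(r_j)^2 .$$

We have $|U_j|\le Cn^{d-1}r_j$ and $p_0-p_1\le17\ell^{-2}$. By Lemma 1, the term $j=0$ is at most $Cn^{d-1}\ell^{-5}$. A term with $j\ge1$ vanishes if $p_j=0$. Otherwise $r_j\sqrt{p_c-p_j}=2^j$, and by (2) the term is at most
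$$Cn^{d-1}\,r_j\cdot16^{j}\ell^{-2}\cdot r_j^{-4}e^{-c2^j}=Cn^{d-1}\ell^{-5}\,128^je^{-c2^j}.$$
Summing over $j$ proves the bounds for $\Phi_n$.

For $\Phi_n^*$, the two arms may end anywhere on the boundary of $R_n$. The argument is unchanged except for the edges of $U_0$ within distance $\ell$ of the lateral boundary. There are at most $C\ell^2n^{d-2}$ of them, and for these we bound the derivatives by $2$. ∎

## 4 Lower bound on the maximal flow

The plan is as follows. In each block of side of order $L$, we select $m\approx\kappa L^{d-6}$ connected sets of critical edges, each of volume of order $L^4$. We call them hubs. Since $\kappa$ is small, revealing them hardly affects the rest of the configuration. A sprinkling of density $\kappa^{-2/3}L^{-2}$ then creates about $\kappa^{2/3}L^{d-6}$ disjoint links between any two large families of hubs in neighbouring blocks. This is much more than $m$, so a union bound covers every way in which a cut can divide the hubs.

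### 4.1 The coupling

We use integers $K\ge3$ and $L\ge K$ and reals $\eta,\kappa\in(0,1)$. They are fixed in Theorem 5, and $L$ is always large in terms of the other three. Set
$$u=Ke_1,\qquad k=\lceil\eta L^4\rceil,\qquad h=\kappa L^{-4},\qquad\delta=\kappa^{-2/3}L^{-2}.$$
Under $\mathbb P$, let $\omega$ be a critical configuration. Declare each vertex a *seed* with probability $h$, and *marked* with probability $\delta$, all these choices being independent. Let $s_x$ be the set of the $K$ edges of the segment from $x-u$ to $x$. The configuration $\omega^+$ is obtained from $\omega$ by opening $s_x$ for every marked $x$.

Opening whole segments costs only a constant factor more than opening single edges.

**Lemma 2** (Cost of the sprinkling). *The configuration $\omega^+$ is stochastically dominated by Bernoulli percolation with parameter $p_c+\Gamma L^{-2}$, where $\Gamma=Kp_c^{-K}\kappa^{-2/3}$.*

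*Proof.* Let $e$ be an edge. Let $\mathcal A$ be an event of positive probability that prescribes $\omega^+$ on a finite set $E$ of edges with $e\notin E$. By sequential coupling, it suffices to show that $\mathbb P(\omega^+(e)=1\mid\mathcal A)\le p_c+Kp_c^{-K}\delta$. By averaging, we may assume that $E$ contains $s_x\setminus\{e\}$ for each of the $K$ segments $s_x$ containing $e$.

Fix such a segment. Unless $\mathcal A$ prescribes that $s_x\setminus\{e\}$ is open, $x$ is unmarked on $\mathcal A$. If it does prescribe this, let $\mathcal A'$ be the event that $\omega^+$ takes the prescribed values on $E\setminus s_x$. This event is independent of the mark of $x$ and of $\omega|_{s_x}$. Thus
$$\mathbb P(x\text{ marked},\mathcal A)=\delta\,\mathbb P(\mathcal A'),\qquad\mathbb P(\mathcal A)\ge p_c^{K}\,\mathbb P(\mathcal A').$$
In both cases $\mathbb P(x\text{ marked}\mid\mathcal A)\le\delta p_c^{-K}$. Since $\omega(e)$ is independent of $\mathcal A$, a union bound completes the proof. ∎

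The next lemma is our source of disjoint paths. Its proof is postponed to section 4.4.

**Lemma 3** (Disjoint critical connections). *Let $V,X,X'$ be finite subsets of $\mathbb Z^d$ with $X\cap X'=\emptyset$. Take a critical configuration, and independently select each vertex with probability $t$. Let $N$ be the maximal number of vertex-disjoint open paths in $V$ from selected points of $X$ to selected points of $X'$. Put $f(a)=\sum_{x\in X}\tau(x,a)$ and $f'(a)=\sum_{x'\in X'}\tau(x',a)$. Then*
$$\mathbb E[2^{-N}]\le\exp\Big(-\frac{t^2}2\sum_{x\in X,\,x'\in X'}\mathbb P_{p_c}(x\leftrightarrow x'\text{ in }V)+\frac{t^3}2\sum_{a\in V}f(a)f'(a)\big(f(a)+f'(a)\big)\Big).$$

For $z\in\mathbb Z^d$, let $B_z=10Lz+\Lambda_{4L}$. These blocks are disjoint. For $g\in B_z$, let $\mathcal C_z(g)$ be the $\omega$-cluster of $g$ in $B_z$. Define
$$H_z=\bigcup_{g\in B_z\text{ seed}}\mathcal C_z(g),\qquad Y_z=\sum_{g\in B_z\text{ seed}}\min(|\mathcal C_z(g)|,k).$$

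**Lemma 4** (Critical boxes). *There exist $b>0$ and $\kappa_0\in(0,1/2]$, depending only on $d$, such that for all $n\ge1$ and $\kappa\le\kappa_0$,*
$$\mathbb E_{p_c}[2^{-\Phi_n}]\le e^{-8b\kappa_0^2n^{d-6}},\qquad\mathbb P\big(|H_z|<2b\kappa L^{d-2}\big)\le e^{-4b\kappa^2L^{d-6}}.$$

*Proof.* Apply Lemma 3 with $V=\Lambda_{4r}$, $X'=([r,2r]\times[-r,r]^{d-1})\cap\mathbb Z^d$, $X=-X'$ and $t=\kappa r^{-4}$. By (1), the first sum is at least $cr^{d+2}$. By (5), the second is at most $Cr^{d+6}$. For suitable $b$ and $\kappa_0$, and all $\kappa\le\kappa_0$, we get
$$\mathbb E[2^{-N}]\le\exp\big(-(c\kappa^2-C\kappa^3)r^{d-6}\big)\le\exp(-8b\kappa^2r^{d-6}).$$
Every path from $X$ to $X'$ in $V$ contains a crossing of $R_r$, so $\Phi_r\ge N$. Taking $r=n$ and $\kappa=\kappa_0$ gives the first claim.

Now take $r=L$, with the seeds as selected points. Let $H\subset H_0$ be the union of the clusters of the seeds in $X$. It is independent of the seeds in $X'$. Therefore
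$$\mathbb E[e^{-2h|H_0|}]\le\mathbb E[(1-h)^{|H\cap X'|}]=\mathbb P(N=0)\le e^{-8b\kappa^2L^{d-6}}.$$
The second claim follows by Markov's inequality. ∎

### 4.2 Renormalization at the correlation length

Set
$$m=\Big\lceil\frac{b\kappa L^{d-2}}{3dk}\Big\rceil.$$
For large $L$,
$$\frac{b\kappa}{6d\eta}L^{d-6}\le m\le\frac{b\kappa}{\eta}L^{d-6}.\tag{8}$$
We call $z$ *equipped* if $H_z$ contains $m$ disjoint sets, each with at least $k$ vertices and each connected by its own $\omega$-open edges. In that case we choose such sets by a fixed rule depending only on $H_z$ and its open edges. They are the *hubs* of $z$.

A *coarse edge* is a pair $\mathbf e=\{z,z'\}$ with $z'=z+e_i$ for some $i$. Its *domain* is $D_{\mathbf e}=10Lz+\Lambda_{30L}$. Each domain meets at most $\Delta=13^dd$ domains, its own included. The blocks $B_z$, $B_{z'}$ and their translates by $u$ lie in $10Lz+\Lambda_{15L}$. By (1), there is $c_0>0$ such that any two points of this last box are $\omega$-connected in $D_{\mathbf e}$ with probability at least $c_0L^{2-d}$. Define $c_1$ by
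$$3c_1=c_0\big(b/(12d)\big)^2.$$

Let $I$ be a family of hubs of $z$, and $I'$ a family of hubs of $z'$. Put
$$X_I=u+\bigcup I,\qquad X_{I'}=u+\bigcup I'.$$
Let $N(I,I')$ be the maximal number of vertex-disjoint $\omega$-open paths in $D_{\mathbf e}\setminus(H_z\cup H_{z'})$ from marked points of $X_I$ to marked points of $X_{I'}$. We call $\mathbf e$ **good** if $z$ and $z'$ are equipped and $N(I,I')\ge m$ whenever $|I|,|I'|\ge m/4$.

To measure the error terms, let $F_z(a)=\sum_{y\in H_z}\tau(y+u,a)$ and
$$Q_1=\sum_{a\in H_z\cup H_{z'}}F_z(a)F_{z'}(a),\qquad Q_2=\sum_{a\in D_{\mathbf e}}F_z(a)F_{z'}(a)\big(F_z(a)+F_{z'}(a)\big).$$
We call $\mathbf e$ **tame** if
$$\max(Y_z,Y_{z'})\le b\kappa L^{d-2}\qquad\text{and}\qquad\max(Q_1,\delta Q_2)\le c_1\kappa^2L^{d-2}.$$
Both properties depend only on the edges, seeds and marks in $D_{\mathbf e}$. Moreover, being tame is a decreasing event.

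**Theorem 5** (Uniform control of the blocks). *For every $\alpha>0$, one can choose $\eta,K,\kappa$, and then $L_0$ and $c_2>0$, such that for all $L\ge L_0$ and every coarse edge $\mathbf e$,*
$$\mathbb P(\mathbf e\text{ is not tame})\le\alpha,\qquad\mathbb P(\mathbf e\text{ is tame but not good})\le\exp(-c_2L^{d-6}).$$

*Proof.* In this proof, the constants $C$ do not depend on $\eta$, $K$, $\kappa$ or $L$.

*Step 1: the error terms.* Let $\rho=\kappa L^{-2}$ and $y,y'\in B_z$. Summing over the position of a seed and using (5), we get $\mathbb P(y\in H_z)\le C\rho$.

If $y,y'\in H_z$, then either they are joined disjointly to two distinct seeds, or they lie in the cluster of one seed. By the BK inequality, (7) and (5),
$$\mathbb P(y,y'\in H_z)\le C\rho^2+C\rho\sum_{x}\tau(y,x)\tau(x,y').$$
Using (5) again, we obtain for every $a$
$$\mathbb E[F_z(a)]\le C\kappa,$$
$$\mathbb E[\mathbf 1_{a\in H_z}F_z(a)]\le C\rho\big(\kappa+\nabla(u)\big)\le C\rho\,(\kappa+K^{-1}),$$
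$$\mathbb E[F_z(a)^2]\le C\kappa^2+C\rho\sum_{y\in B_z}\tau(y+u,a)\,\nabla(y+u-a)\le C\kappa^2+C\rho L.$$
In the last line we bounded the summand by $C\langle y+u-a\rangle^{1-d}$. For $L\ge1/\kappa$, we have $\rho L\le\kappa^2$.

The sets $H_z$ and $H_{z'}$ are independent. It follows that
$$\mathbb E[Q_1]\le C(\kappa+K^{-1})\,\kappa^2L^{d-2},\qquad\delta\,\mathbb E[Q_2]\le C\delta\kappa^3L^d=C\kappa^{1/3}\,\kappa^2L^{d-2}.$$
By (4), $\mathbb E[Y_z]\le Ch|B_z|\sqrt k\le C\sqrt\eta\,\kappa L^{d-2}$ for large $L$. Markov's inequality now gives
$$\mathbb P(\mathbf e\text{ is not tame})\le C\big(\sqrt\eta+K^{-1}+\kappa^{1/3}\big).$$
We fix $\eta$, then $K$, then $\kappa\le\kappa_0$, so that this is at most $\alpha$ and
$$(\log8)\,b\kappa/\eta\le c_1\kappa^{2/3}/4.\tag{9}$$

*Step 2: existence of the hubs.* A connected subgraph of $\mathbb Z^d$ with $W\ge k$ vertices contains at least $W/(3dk)$ disjoint connected sets of size at least $k$. To see this, root a spanning tree and pick a deepest vertex whose subtree has at least $k$ vertices. That subtree has at most $2dk$ vertices. Remove it, and repeat until fewer than $k$ vertices remain. The number $j\ge1$ of removed subtrees satisfies $W\le2dkj+k\le3dkj$.

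The clusters of $H_z$ with fewer than $k$ vertices have total volume at most $Y_z$. So if $\mathbf e$ is tame and $|H_z|\ge2b\kappa L^{d-2}$, the other clusters have total volume at least $b\kappa L^{d-2}$, and $z$ is equipped. By Lemma 4,
$$\mathbb P(\mathbf e\text{ is tame and one of its endpoints is not equipped})\le2e^{-4b\kappa^2L^{d-6}}.\tag{10}$$

*Step 3: links between hubs.* Condition on the seeds, on $H_z$ and $H_{z'}$, and on the states of the edges of $B_z$ and $B_{z'}$ that touch these sets. This determines the hubs, and whether $\mathbf e$ is tame. The marks, and the edges with both endpoints in $V=D_{\mathbf e}\setminus(H_z\cup H_{z'})$, keep their original product law.

Suppose that $\mathbf e$ is tame and that both endpoints are equipped. Fix $I,I'$ with $|I|,|I'|\ge m/4$. The sets $X_I$ and $X_{I'}$ are disjoint, and each has at least $mk/4\ge b\kappa L^{d-2}/(12d)$ points. For these two sets, the functions of Lemma 3 satisfy $f\le F_z$ and $f'\le F_{z'}$. By (6) and the definition of $c_1$,
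$$\sum_{x\in X_I,\,x'\in X_{I'}}\mathbb P_{p_c}(x\leftrightarrow x'\text{ in }V)\ge3c_1\kappa^2L^{d-2}-Q_1\ge2c_1\kappa^2L^{d-2}.$$
We apply Lemma 3 with $t=\delta$ and use $\delta Q_2\le c_1\kappa^2L^{d-2}$. The conditional expectation of $2^{-N(I,I')}$ is at most
$$\exp\big(-\tfrac12\delta^2c_1\kappa^2L^{d-2}\big)=\exp\big(-\tfrac12c_1\kappa^{2/3}L^{d-6}\big).$$

There are at most $4^m$ pairs $(I,I')$. By Markov's inequality, (8) and (9), the conditional probability that $\mathbf e$ is not good is at most
$$8^m\exp\big(-\tfrac12c_1\kappa^{2/3}L^{d-6}\big)\le\exp\big(-\tfrac14c_1\kappa^{2/3}L^{d-6}\big).$$
Together with (10), this proves the theorem. ∎

We now relate good edges to cuts. Let $A\subset\mathbb Z^d$. An equipped site is *occupied* by $A$ if at least half of its hubs meet $A$. A site $z$ that is not equipped is occupied by $A$ if $10Lz\in A$.

**Lemma 5** (Good edges are costly to cut). *Suppose that $\mathbf e$ is good and that exactly one of its endpoints is occupied by $A$. Then $D_{\mathbf e}$ contains at least $m/(K+1)$ edges that are $\omega^+$-open and join $A$ to its complement.*

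*Proof.* The definition of a good edge is symmetric, so suppose that $z$ is occupied and $z'$ is not. A hub meeting both $A$ and its complement contains an open edge between them. If $z$ has at least $m/4$ such hubs, we are done, because $K\ge3$.

Otherwise, the family $I$ of hubs of $z$ contained in $A$ has at least $m/4$ members. So does the family $I'$ of hubs of $z'$ disjoint from $A$. Take $m$ paths as in the definition of $N(I,I')$. Extend each of them by the segments $s_x$ and $s_{x'}$ at its two marked endpoints. This gives $m$ walks in $D_{\mathbf e}$, open in $\omega^+$, from $A$ to its complement. The $2m$ segments are distinct, and an edge lies in at most $K$ segments. Hence each edge is used by at most $K+1$ of the walks. ∎

### 4.3 From blocks to cutsets

Theorem 5 only bounds the probability of not being tame by a small constant. This is enough for an exponential estimate, because tameness and small flow are both decreasing events.

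*Proof of Theorem 4.* In Proposition 2 we have $n^{d-1}\ell^{-5}\asymp S$. This gives $\mathbb E_p[\Phi_n]\le CS$ and $\mathbb P_p(\Phi_n=0)\ge e^{-CS}$. It remains to prove
$$\mathbb P_p(\Phi_n\le cS)\le e^{-cS},\tag{11}$$
which also yields the lower bound on the mean, since $S\ge1$.

*Step 1: counting coarse cutsets.* Call a *barrier* an inclusion-minimal set of edges of $\Lambda_M$ separating $\{z_1=-M\}$ from $\{z_1=M\}$ in $\Lambda_M$. A barrier has at least $J=(2M+1)^{d-1}$ edges.

By minimality, a barrier contains no edge lying in one of the two faces. It is therefore also a minimal cutset between a vertex of one face and a vertex of the other. Unit squares generate the cycle space of $\Lambda_M$. By Lemma 1 of [26], a barrier is then connected for the relation of belonging to a common unit square. As $\Lambda_M$ has at most $dJ^2$ edges, the number of barriers with $j$ edges is at most $C_*^j$, where $C_*$ depends only on $d$.

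Suppose that each coarse edge has a certain property with probability at most $q$, and that this property depends only on its domain. Among any $i$ coarse edges, at least $i/\Delta$ have pairwise disjoint domains. Hence
$$\mathbb P(\text{at least a third of the edges of some barrier have the property})\le\sum_{j\ge J}\big(2C_*q^{1/(3\Delta)}\big)^j.\tag{12}$$
Choose $\alpha$ with $2C_*\alpha^{1/(3\Delta)}\le1/3$, and take the constants of Theorem 5 for this $\alpha$. They now depend only on $d$.

*Step 2: small boxes.* For $\varepsilon>0$, let $L=\max(L_0,\lceil\sqrt{\Gamma/\varepsilon}\,\rceil)$. Then $L\asymp\varepsilon^{-1/2}$, and $\mathbb P_p$ dominates $\omega^+$ by Lemma 2. If $\varepsilon=0$ or $n<20L$, then $S\asymp n^{d-6}$. In this case (11) follows from Lemma 4, Markov's inequality and monotonicity in $p$.

*Step 3: large boxes.* Let $n\ge20L$ and $M=\lceil n/(10L)\rceil+1$. The domains of all coarse edges of $\Lambda_M$ lie in the prism $\mathbb Z\times[-4n,4n]^{d-1}$. The blocks with $z_1=-M$ lie in $\{x_1<-n\}$, and those with $z_1=M$ lie in $\{x_1>n\}$.

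Let $\mathcal T$ be the event that, in every barrier, fewer than a third of the edges are not tame. Let $\mathcal B$ be the event that, in some barrier, at least a third of the edges are tame but not good. By (12) and Theorem 5, provided $L_0$ was taken large enough,
$$\mathbb P(\mathcal T)\ge\tfrac12,\qquad\mathbb P(\mathcal B)\le\tfrac12\exp(-cL^{d-6}J).$$
On $\mathcal T\setminus\mathcal B$, every barrier contains at least $J/3$ good edges.

By the max-flow min-cut theorem, there is a set $A_0\subset R_n$ that contains the left face, avoids the right face, and is joined to $R_n\setminus A_0$ by exactly $\Phi_n(\omega^+)$ edges open in $\omega^+$. Let $A=A_0\cup\{x_1<-n\}$. Inside the prism, $A$ has no other open boundary edge.

The sites with $z_1=-M$ are occupied by $A$, and those with $z_1=M$ are not. So the coarse edges with exactly one occupied endpoint contain a barrier. Each lattice edge lies in at most $\Delta$ domains. Lemma 5 thus shows that, on $\mathcal T\setminus\mathcal B$,
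$$\Phi_n(\omega^+)\ge\frac{mJ}{3(K+1)\Delta}.$$

Let $\mathcal D$ be the event that this inequality fails. Both $\mathcal D$ and $\mathcal T$ are decreasing in the edges, seeds and marks, and $\mathcal D\cap\mathcal T\subset\mathcal B$. By the Harris inequality,
$$\mathbb P(\mathcal D)\le\frac{\mathbb P(\mathcal D\cap\mathcal T)}{\mathbb P(\mathcal T)}\le2\,\mathbb P(\mathcal B)\le\exp(-cL^{d-6}J).$$
By (8), $mJ\asymp L^{d-6}J\asymp n^{d-1}L^{-5}\asymp S$. Since $\mathbb P_p$ dominates $\omega^+$, we obtain (11). ∎

### 4.4 Proof of Lemma 3

Enumerate $X=\{x_1,\dots,x_r\}$. Let $N_i$ be defined as $N$, with $X$ replaced by $\{x_1,\dots,x_i\}$. Let $\mathcal K_i$ be the union of the clusters in $V$ of the selected points among $x_1,\dots,x_i$, a point outside $V$ having an empty cluster. Thus $N_0=0$ and $\mathcal K_0=\emptyset$. For a deterministic set $W\subset V$, put
$$g_i(W)=\mathbb P(x_i\text{ is connected in }V\setminus W\text{ to a selected point of }X').$$
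This is a decreasing function of $W$.

Reveal which of $x_1,\dots,x_{i-1}$ are selected. Then reveal $\mathcal K_{i-1}$, the edges of $V$ touching it, and which points of $X'\cap\mathcal K_{i-1}$ are selected. This determines $N_{i-1}$. It gives no information on the edges of $V\setminus\mathcal K_{i-1}$, nor on the selection of $x_i$ or of the points of $X'\setminus\mathcal K_{i-1}$.

If $x_i$ is selected and is connected in $V\setminus\mathcal K_{i-1}$ to a selected point of $X'$, then $N_i\ge N_{i-1}+1$. Consequently,
$$\mathbb E[2^{-N_i}]\le\mathbb E\Big[2^{-N_{i-1}}\Big(1-\frac t2g_i(\mathcal K_{i-1})\Big)\Big]\le\mathbb E[2^{-N_{i-1}}]\Big(1-\frac t2\,\mathbb E[g_i(\mathcal K_{i-1})]\Big).$$
The second step is the Harris inequality, since $2^{-N_{i-1}}$ and $g_i(\mathcal K_{i-1})$ are both decreasing in the edges and the selections. By induction,
$$\mathbb E[2^{-N}]\le\exp\Big(-\frac t2\sum_{i=1}^r\mathbb E[g_i(\mathcal K_{i-1})]\Big).\tag{13}$$

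Fix $W$, and let $Z$ be the number of selected points of $X'$ connected to $x_i$ in $V\setminus W$. We have $\mathbf 1_{Z\ge1}\ge Z-Z(Z-1)$. Applying (6) to $\mathbb E[Z]$ and (7) to $\mathbb E[Z(Z-1)]$ gives
$$g_i(W)\ge t\sum_{x'\in X'}\mathbb P_{p_c}(x_i\leftrightarrow x'\text{ in }V)-t\sum_{a\in W}\tau(x_i,a)f'(a)-t^2\sum_{a\in V}\tau(x_i,a)f'(a)^2.$$
Take $W=\mathcal K_{i-1}$, use $\mathbb P(a\in\mathcal K_{i-1})\le tf(a)$, and sum over $i$. We find
$$\sum_{i=1}^r\mathbb E[g_i(\mathcal K_{i-1})]\ge t\sum_{x\in X,\,x'\in X'}\mathbb P_{p_c}(x\leftrightarrow x'\text{ in }V)-t^2\sum_{a\in V}\big(f(a)^2f'(a)+f(a)f'(a)^2\big).$$
Inserting this into (13) proves the lemma. ∎

## 5 Proof of Theorems 1, 2 and 3

*Proof of Theorem 1.* Fix $p\in(p_c,1/2]$. For large $n$, we have $S=n^{d-1}\varepsilon^{5/2}$. Since $\Phi_n^*\ge\Phi_n$, Theorem 4 shows that $\beta_p(e_1)$ and $\sigma_p(e_1)$ are at least $c\varepsilon^{5/2}$.

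For large $n$, the scale $\ell$ of Proposition 2 does not depend on $n$ and satisfies $\ell\asymp\varepsilon^{-1/2}$. The extra term $C\ell^2n^{d-2}$ is then negligible compared with $n^{d-1}$. So $\beta_p(e_1)$ and $\sigma_p(e_1)$ are at most $C\varepsilon^{5/2}$.

Finally, any norm $\nu$ that is invariant under the lattice symmetries satisfies $\nu(e_1)\|v\|_\infty\le\nu(v)\le\nu(e_1)\|v\|_1$. This extends the estimates to all directions. ∎

*Proof of Theorem 2.* For a norm $\nu$, let $\mathcal I(\nu)$ be the minimum of $\int_{\partial E}\nu(n_E)\,d\mathcal H^{d-1}$ over sets $E\subset\mathbb R^d$ with Lipschitz boundary and volume $1/\theta_p$. Here $n_E$ is the outer unit normal. The first limit in the statement equals $\mathcal I(\beta_p)$, by Dembin's theorem [13]. The second equals $\mathcal I(\sigma_p)$, by the Wulff theorem for percolation [8].

By Theorem 1, the Euclidean isoperimetric inequality and (4), both are of order
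$$\varepsilon^{5/2}\,\theta_p^{-(d-1)/d}\asymp\varepsilon^{3/2+1/d}.\qquad∎$$

*Proof of Theorem 3.* Write $\mathbb S_w=\mathbb Z^2\times\{0,\dots,w\}^{d-2}$.

For the upper bound, choose $\alpha$ with $\sum_{j\ge1}j4^j(2\alpha)^{j/\Delta}<1$ and apply Theorem 5. We may assume that $w$ is large, and we set $L=\lfloor w/60\rfloor$. Then each coarse edge fails to be good with probability at most $2\alpha$. By the Peierls argument, with positive probability the coarse plane $\mathbb Z^2\times\{0\}^{d-2}$ contains an infinite self-avoiding path of good edges starting from $0$. Their domains lie in a translate of $\mathbb S_w$.

Let $A$ be the set of vertices joined to the hubs of $0$ by $\omega^+$-open paths in this translate. No open edge of the translate leaves $A$. By Lemma 5, every site of the path is occupied by $A$, so $A$ is infinite. As $A$ is a finite union of clusters, one of them is infinite. Lemma 2 now gives $p_c(\mathbb S_w)\le p_c+\Gamma L^{-2}\le p_c+Cw^{-2}$.

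For the lower bound, (T) gives
$$\chi:=\sup_{x\in\mathbb S_w}\sum_{y\in\mathbb S_w}\tau(x,y)\le Cw^2+C\sum_{r>w}r\,w^{d-2}\,r^{2-d}\le Cw^2.$$
Realize $\mathbb P_p$ as the union of a critical configuration and an independent sprinkling of edges with density $s=\varepsilon/(1-p_c)$. An open self-avoiding path that uses $j$ sprinkled edges splits into $j+1$ disjoint critical paths. By the BK inequality, the mean size of a cluster in $\mathbb S_w$ is at most $\sum_{j\ge0}(2ds)^j\chi^{j+1}$. This is finite when $\varepsilon\le cw^{-2}$, so $p_c(\mathbb S_w)\ge p_c+cw^{-2}$. ∎
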